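# Suslin's cancellation conjecture over rings of algebraic integers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Suslin's cancellation conjecture, in rank at least 3, for finitely presented algebras over the cyclotomic integers and over the ring of all algebraic integers. In the second case, cancellation holds for flat algebras two steps below the Krull dimension. No smoothness is assumed and no prime is inverted.

## 1. Introduction

Let $A$ be a ring (rings are commutative, and projective modules are finitely generated of constant rank). A projective $A$-module $P$ is *cancellative* if $P\oplus A^k\simeq Q\oplus A^k$ implies $P\simeq Q$. When $A$ is noetherian of dimension $d$, Bass showed that this holds in rank $>d$. The bound has been lowered in two settings.

* *Geometry.* For affine algebras over an algebraically closed field, Suslin [Su1] obtained rank $d$, and his cancellation conjecture concerns rank $d-1$. Fasel, Rao and Swan [FRS] proved it for free modules over normal algebras of dimension $\ge4$ with $(d-1)!$ invertible. Fasel [Fas] proved it for all projective modules over smooth algebras with $d!$ invertible. Banerjee, Fasel and Lerbet [BFL] recently extended both results to real varieties with few real points. For singular surfaces and threefolds, see [FY].
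* *Arithmetic.* For finitely generated rings of dimension $d\geq2$, Vaserstein [VS, §18] and Mohan Kumar, Murthy and Roy [MMR] obtained rank $d$. The tangent module of a sphere over $\mathbb Z$ shows that this is optimal.

The sphere is a counterexample because of its real points, and it disappears over $\mathbb Z[i]$. In the spirit of [BFL], one may ask whether Suslin's conjecture holds for arithmetic schemes without real points, once the ring of constants is large enough. The obstruction theory used in [Fas] and [BFL] needs a smooth variety over a field, so it does not apply. We answer the question by a different method.

For a subfield $K\subseteq\overline{\mathbb Q}$, let $\mathcal O_K$ be the integral closure of $\mathbb Z$ in $K$. A ring has *no real points* if it admits no homomorphism to $\mathbb R$. This is automatic for $\mathcal O_K$-algebras when $\sqrt{-1}\in K$.

**Theorem 1.** *Let $K\subseteq\overline{\mathbb Q}$ contain $\mathbb Q^{\rm ab}\cap\mathbb R$. Let $A$ be a finitely presented $\mathcal O_K$-algebra of Krull dimension $d$ with no real points. Then projective $A$-modules of rank $\geq\max(d-1,3)$ are cancellative.*

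Over all algebraic integers, the base no longer contributes to the bound.

**Theorem 2.** *Let $K$ be $\overline{\mathbb Q}$ or $\overline{\mathbb Q}\cap\mathbb R$. Let $A$ be a finitely presented $\mathcal O_K$-algebra with no real points, whose fibres over $\mathcal O_K$ have dimension $\leq n$. Then projective $A$-modules of rank $\geq\max(n-1,3)$ are cancellative.*

**Corollary 3.** *Let $A$ be a finitely generated ring of dimension $d$, and let $P$ and $Q$ be stably isomorphic projective $A$-modules of rank $\rho\geq3$.*

1. *If $\rho\geq d-1$, they become isomorphic over $A\otimes\mathbb Z[\zeta]$ for some root of unity $\zeta$.*
2. *If $\rho\geq d-2$ and $A$ is torsion free, they become isomorphic over $A\otimes\mathcal O_F$ for some number field $F$.*

For instance, a smooth affine complete intersection over $\mathbb Z$ of relative dimension $\ge 3$ becomes parallelisable over some $\mathbb Z[\zeta]$.

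*Remark 4.* The bounds $d-1$ and $n-1$ cannot be lowered in general. For each prime $p$ and each algebraically closed field, Mohan Kumar [MK] constructed a non-free stably free module of rank $p$ in dimension $p+2$. His examples over $\overline{\mathbb F}_q$ descend to finitely generated rings and show that both theorems are sharp. Those over $\overline{\mathbb Q}$ do the same for Corollary 3(2).

The proof has two independent parts. Both concern the elementary symplectic Witt group $W_E$ of [VS].

**Theorem 5.** *Let $C$ be an algebra as in Theorem 1 with $d\leq3$, or as in Theorem 2 with $n\leq3$. Then $W_E(C)$ is divisible.*

To prove this, we divide a class separately on the generic fibre and on finitely many special fibres. The results glue because the overlap is a $\mathbb Q$-algebra of cohomological dimension $\leq3$, over which $W_E$ is uniquely divisible. This is why residue characteristics cause no trouble.

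The second part derives cancellation from divisibility. It works for any suitable notion of dimension (Theorem 4.1). For the Krull dimension it reads as follows.

**Theorem 6.** *Let $A$ be a noetherian ring of dimension $d$ in which $-1$ is a sum of squares. Suppose that $W_E(C)$ is divisible for every finite $A$-algebra $C$ of dimension $\leq3$. Then projective $A$-modules of rank $\geq\max(d-1,3)$ are cancellative.*

The strategy of cutting a row down to a threefold and dividing its Vaserstein symbol is that of [FRS]. There, smoothness is needed to make the symbol injective, through a theorem of Rao and van der Kallen [RvdK]. We avoid this injectivity by lifting an element of $\mathrm{SL}_4=\mathrm{Spin}_6$ to an ambient fourfold. For the description of the symbol by spin groups, see [Chi]. The passage from free to projective modules uses double rings as in [DK], and its $K_1$-step is modelled on the use of Suslin matrices in [Fas]. Schäppi [Schä] earlier applied excision for symplectic $K$-theory without $1/2$ to projective modules.

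The ambient fourfold is the reason for the restriction to rank $\geq3$. We do not treat modules of rank 2.

**Contents.** Section 2 introduces dimension functions and the facts we need about the Vaserstein symbol. Section 3 proves Theorem 5. Section 4 proves the cancellation theorems.

## 2. Preliminaries

For $p$ in a projective module $P$, we write $O(p)=\{\phi(p):\phi\in P^*\}$. Thus $p$ is unimodular when $O(p)=A$. An *elementary transformation* of a direct sum is a product of maps $1+h$, where $h$ sends one summand to another. Such transformations lift along surjections of rings and have trivial class in $K_1$. In $A\oplus P$ we set $e=(1,0)$, and $z^{(m)}=(a^m,p)$ for $z=(a,p)$. For an ideal $I$, the *double* of $A$ is the $A$-algebra $D_I=A\times_{A/I}A$.

### 2.1. Dimension functions

**Definition 2.1.** Let $\mathcal C$ be a class of rings and let $\delta:\mathcal C\to\mathbb N\cup\{-\infty\}$ be an isomorphism invariant that equals $-\infty$ exactly on the zero ring. The pair $(\mathcal C,\delta)$ is *admissible* if the following hold for all $A\in\mathcal C$ and all finitely generated ideals $I$.

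* **(D1)** The element $-1$ is a sum of squares in $A$, and the ideals $\operatorname{Ann}(s^i)$ stabilise for each $s\in A$. The rings $A/I$ and $D_I$ lie in $\mathcal C$ and have $\delta\leq\delta(A)$. The value $\delta(A/I)$ depends only on $\sqrt I$.
* **(D2)** If $(a,p)\in A\oplus P$ is unimodular, there is $q\in P$ with $\delta(A/O(p+aq))\leq\delta(A)-\operatorname{rk}P$.
* **(D3)** For every line bundle $L$ there is $t\in A$ such that $L_t$ is free, $\delta(A/t)\leq\delta(A)-1$ and $\delta(A/(I,t))\leq\delta(A/I)-1$.

Let $(v',v'')\in M'\oplus M''$ be unimodular. By (D2), an elementary transformation achieves $\delta(A/O(v''))\leq\delta(A)-\operatorname{rk}M''$. Also, $A$ has stable rank $\leq\delta(A)+1$, and $E_r(A)$ is transitive on $\operatorname{Um}_r(A)$ for $r\geq\delta(A)+2$.

**Lemma 2.2.** *The following pairs are admissible.*

* *(a) Finite algebras over a ring as in Theorem 6, with the Krull dimension.*
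* *(b) The algebras of Theorem 1, with the Krull dimension.*
* *(c) The algebras of Theorem 2, with the maximal dimension of a fibre.*

*Proof.* In (a), (D1) is clear and (D2) is the Eisenbud–Evans theorem [EE]. For (D3), note that $L$ is free over the semilocalisation at the minimal primes of $A$ and of $I$.

In (b) and (c), any finite set of data descends to a finitely generated $\mathcal O_F$-algebra $A_0$, where $F\subseteq K$ is a number field. The ring $A=A_0\otimes_{\mathcal O_F}\mathcal O_K$ is integral and faithfully flat over $A_0$. By the Artin–Lang theorem, $-1$ is a sum of squares in $A$. So (D1) holds, and (b) follows from the arguments for (a) applied to $A_0$.

For (c) we use the following fact: *a constructible set $T\subseteq\mathbb A^k_{\mathcal O_F}$ that is dense in no fibre is avoided by some $\mathcal O_K$-point.* Indeed, each irreducible component of $\overline T$ has all its fibres of dimension $<k$. So the complement of $\overline T$ is an open set surjecting onto $\operatorname{Spec}\mathcal O_F$, and it has a point over the algebraic integers by Skolem's theorem. In the real case, take $F\neq\mathbb Q$, so that $F$ has a second archimedean place. By [MB, Théorème 1.3], the point may then be chosen totally split at the place $F\subset\mathbb R$.

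Now let $q_1,\dots,q_k$ generate $P$, and let $Z\subseteq\operatorname{Spec}A_0\times\mathbb A^k$ be the zero locus of $p+a\sum t_iq_i$. It is an affine space bundle of relative dimension $k-\operatorname{rk}P$ over $\{a\neq0\}$. Its fibres over $\mathcal O_F$ therefore have dimension $\leq\delta(A)+k-\operatorname{rk}P$. Let $T$ be the set over which $Z\to\mathbb A^k_{\mathcal O_F}$ has a fibre of dimension $>\delta(A)-\operatorname{rk}P$. It is constructible and dense in no fibre, which gives (D2).

The same argument applies to $A$ and $A/I$ simultaneously. It gives $\lambda\in L$ and $\mu\in L^{-1}$ whose zero loci lower both dimensions. Then $t=\mu(\lambda)$ satisfies (D3). ∎

### 2.2. Unimodular rows

Write $\sim$ for equivalence under $E_r(A)$. We use three classical facts, valid over any ring for $r\geq3$.

* **(U1)** If $(r-1)!$ divides $m$ and $z\in\operatorname{Um}_r(A)$, then $z^{(m)}\in\mathrm{SL}_r(A)e$ [Su2, Theorem 2].
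* **(U2)** For unimodular $z$, one has $(z_1^m,z_2,\dots,z_r)\sim(z_1,\dots,z_{r-1},z_r^m)$ [Va2].
* **(U3)** If $x\cdot y=x'\cdot y=1$, then $x\sim x'$ [Su3, §1].

### 2.3. The Vaserstein symbol

Let $J$ denote the standard alternating matrix of any even size. The group $W_E(C)$ consists of alternating matrices of Pfaffian 1, up to adding copies of $J$ and congruence by elementary matrices. The alternating matrices of size 4 are

$$\psi(x,y)=\begin{pmatrix}0&x_1&x_2&x_3\\-x_1&0&y_3&-y_2\\-x_2&-y_3&0&y_1\\-x_3&y_2&-y_1&0\end{pmatrix},\qquad \operatorname{Pf}\psi(x,y)=x\cdot y .$$

For $x\cdot y=1$, the class $V(x)=[\psi(x,y)]$ depends only on the $E_3(C)$-orbit of $x$ [VS, §5].

**Lemma 2.3.** *Let $(\mathcal C,\delta)$ be admissible, and let $C\in\mathcal C$ have $\delta(C)\leq3$.*

1. *The map $V$ is surjective.*
2. *If two matrices $\psi,\psi'$ of size 4 have the same class in $W_E(C)$, then $\psi'=\sigma^T\psi\sigma$ for some $\sigma\in\mathrm{SL}_4(C)$ with trivial class in $K_1(C)$.*
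3. *If $\delta(C)\leq2$, then $V$ is injective on $\operatorname{Um}_3(C)/E_3(C)$.*

*Proof.* The group $E_r(C)$ is transitive on unimodular rows for $r\geq5$, so (1) is [VS, Theorem 5.2(b)].

For (2), suppose that $\epsilon^T(\varphi\perp J_2)\epsilon=\varphi'\perp J_2$ in size $2k\geq6$, with $[\epsilon]=0$. Let $f$ be the last basis vector. By [VS, Lemma 5.5], its orbits under $E_{2k}$ and $E_{2k}\cap\mathrm{Sp}(\varphi\perp J_2)$ agree. We may therefore assume that $\epsilon f=f$. Then $\epsilon$ induces on $f^\perp/f$ a congruence between $\varphi$ and $\varphi'$ with the same class in $K_1$. Repeat until the size is 4.

If $\delta(C)\leq2$, then moreover $\sigma\in E_4(C)$ by injective stability [Va1]. So (3) is [VS, Theorem 5.2(c)]. ∎

**Lemma 2.4.** *If $I$ lies in the Jacobson radical of $C$, then $W_E(C)\to W_E(C/I)$ is bijective.*

*Proof.* For surjectivity, lift a matrix and rescale a basis vector to correct its Pfaffian. A class in the kernel has a representative $\psi\equiv J \bmod I$. Symplectic Gram–Schmidt gives $g\equiv1\bmod I$ with $g^T\psi g=J$. Then $\det g=1$, so $g$ is elementary. ∎

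For unimodular $(a,b)$, let $[a,b]\in K_1\mathrm{Sp}$ be the class of a matrix in $\mathrm{SL}_2$ with first row $(a,b)$.

**Lemma 2.5.** *If $c\in C$ is a non-zero-divisor, there is a homomorphism $K_1\mathrm{Sp}(C/c)\to W_E(C)$ sending $[a,b]$ to $V(c,a,b)$.*

*Proof.* Let $\Delta$ be block diagonal with blocks $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$, so that $\Delta J\Delta=-J$. For a matrix $\gamma$ over $C$ that is symplectic modulo $c$, put

$$\Psi(\gamma)=U^T(cJ\perp c^{-1}J)\,U,\qquad U=\begin{pmatrix}1&c^{-1}\Delta\gamma\\0&1\end{pmatrix}.$$

Its upper blocks are $cJ$ and $J\Delta\gamma$, and its lower right block is $c^{-1}(J-\gamma^TJ\gamma)$. So it is an alternating matrix over $C$ of Pfaffian 1.

Replacing $\gamma$ by $\gamma+cZ$ changes $\Psi$ by the elementary congruence $\left(\begin{smallmatrix}1&\Delta Z\\0&1\end{smallmatrix}\right)$. Replacing $\gamma$ by $\gamma\epsilon$, with $\epsilon$ elementary symplectic, changes it by the congruence $1\perp\epsilon$. The class of $\Psi$ is additive for orthogonal sums. In size 2, the first row of $\Psi(\gamma)$ is $(0,c,a,b)$. In particular the identity matrix is sent to zero, and the lemma follows. ∎

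**Lemma 2.6.** *If $-1$ is a sum of squares in $C$, there is $m_0\geq1$ such that $V(w^{(m)})=mV(w)$ for all $w\in\operatorname{Um}_3(C)$ and all multiples $m$ of $m_0$.*

*Proof.* We may replace $C$ by the universal ring carrying a unimodular row $(a,b,c)$, a dual row, and an expression $-1=\sum x_i^2$. There $c$ is a non-zero-divisor. Cyclic permutations of three entries are elementary. By Lemma 2.5, it thus suffices to prove that $[a^m,b]=m[a,b]$.

We first recall a relation from [BMS, §13]:

$$[x,b]+[y^2,b]=[xy^2,b].\tag{2.1}$$

To see it, consider symplectic matrices in block form with upper half $(X,bI_2)$, where $X$ is symmetric. The class of such a matrix depends only on $X$. It is unchanged under $X\mapsto X+bS$ for symmetric $S$, and under $X\mapsto gXg^T$ for $g\in E_2$. Now take $X=\operatorname{diag}(x,y^2)$ and $g\equiv\operatorname{diag}(y,y^{-1})\bmod b$.

If $aa'\equiv1\bmod b$, inverting a matrix shows that $[a',b]=-[a,-b]$. So (2.1) gives

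$$[a^{2k},b]=k[a^2,b]=k([a,b]+[a,-b]).$$

There is a square matrix $T$, of some size $\nu$, with $T^TT=\sum x_i^2=-1$. It is obtained by iterating $T\mapsto\left(\begin{smallmatrix}T&x_i\\-x_i&T^T\end{smallmatrix}\right)$. The matrix $\operatorname{diag}(T,-T)$ is symplectic, and conjugating by it shows that $\nu[a,b]=\nu[a,-b]$. Take $m_0=2\nu$. ∎

### 2.4. Symplectic $K$-theory

Let $\mathcal V(C)$ be the connective cover of the fibre of the forgetful map $K\mathrm{Sp}(C)\to K(C)$. An invertible alternating matrix $\psi$ defines the element $[\psi]-[J]$ of $\pi_0\mathcal V(C)$. This gives a natural isomorphism

$$W_E(C)\oplus C^\times\simeq\pi_0\mathcal V(C),$$

where the second summand records the Pfaffian. Indeed, both sides occupy the middle of an exact sequence $K_1\mathrm{Sp}\to K_1\to\ast\to K_0\mathrm{Sp}\to K_0$; see [VS, §3] and [FRS, §4]. Let $\mathcal W(C)$ be the fibre of the Pfaffian $\mathcal V(C)\to C^\times$. Then $\pi_0\mathcal W=W_E$, and $\mathcal W$ commutes with filtered colimits.

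**Proposition 2.7.** *Let $N\in C$ and $C^\sharp=(1+NC)^{-1}C$. There is an exact sequence*

$$\pi_1\mathcal W(C^\sharp_N)\to W_E(C)\to W_E(C_N)\oplus W_E(C^\sharp)\to W_E(C^\sharp_N).$$

*Proof.* Consider the square of these four rings. Its $K$-theory spectra form a cartesian square, and so do its Grothendieck–Witt spectra of alternating forms, once one restricts to complexes whose class comes from $K_0(C)$. This is [CDH, Proposition 4.4.21], which does not require $1/2$; see also [CHN, §4]. By [HS], the underlying spaces are the classical group completions. By cofinality, the restriction on classes does not change $\mathcal V$. So $\Omega^\infty\mathcal V$ gives a cartesian square. The units do as well, hence so does $\Omega^\infty\mathcal W$. ∎

## 3. Some divisibility statements

### 3.1. Characteristic zero

**Proposition 3.1.** *Let $B$ be a noetherian $\mathbb Q$-algebra of finite dimension. Suppose that $B$ and its residue fields have étale cohomological dimension $\leq3$. Then $W_E(B)$ is uniquely divisible and $\pi_1\mathcal W(B)$ is divisible.*

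*Proof.* Fix a prime $\ell$. We must show that $\pi_i(\mathcal W(B)/\ell)=0$ for $i=0,1$. A superscript "ét" denotes étale hypersheafification.

By [Sch, Theorem 6.1], $\mathcal V$ is the connective cover of $\Omega GW^{[3]}$. No residue field of $B$ is formally real, so $GW^{[3]}\simeq K^{hC_2}$ for the corresponding involution [BKSØ, Theorem 2.4].

The Quillen–Lichtenbaum theorem ([RØ], [CM, Theorem 6.18]) says that the fibre of $K(B)/\ell\to(K/\ell)^{\text{ét}}(B)$ has no homotopy in positive degrees. Homotopy fixed points preserve this property. Hence

$$\mathcal W(B)/\ell\longrightarrow\Omega GW^{[3]}(B)/\ell\longrightarrow\Omega\big((K/\ell)^{\text{ét}}(B)\big)^{hC_2}$$

is injective on $\pi_0$ and $\pi_1$. For the first arrow, we use that $W_E(B)$ is a direct summand of $\pi_0\mathcal V(B)$. The target is an étale hypersheaf, so the composite factors through $(\mathcal W/\ell)^{\text{ét}}(B)$.

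It remains to show that this last spectrum has trivial $\pi_0$ and $\pi_1$. Since $\operatorname{cd}B\leq3$, the descent spectral sequence reduces us to showing that the stalks of $\mathcal W/\ell$ have no homotopy in degrees $\leq4$.

Let $S$ be a strict henselisation of $B$. Gabber–Suslin rigidity and the homotopy fixed point theorem identify $\mathcal V(S)/\ell$ with $\mathcal V(\mathbb C)/\ell$ in positive degrees. By Karoubi's comparison with topology [Kar], these homotopy groups are $\pi_i(U/\mathrm{Sp};\mathbb Z/\ell)$. They equal $\mathbb Z/\ell,0,0,0$ for $i=1,2,3,4$. The first maps onto $\mu_\ell(S)$, hence isomorphically, and $W_E(S)=0$. This proves the claim. ∎

### 3.2. Positive characteristic

**Lemma 3.2.** *If $Y$ is smooth and affine of dimension $\leq2$ over $k=\overline{\mathbb F}_p$, then $K_1\mathrm{Sp}(Y)$ is divisible.*

*Proof.* By [Sta] and [AHW], $K_1\mathrm{Sp}(Y)=[Y,\mathrm{Sp}]_{\mathbb A^1}$. The space $\mathrm{Sp}$ is $\mathbb A^1$-connected with $\pi_1^{\mathbb A^1}=\mathbf K_2^{MW}$ [Mor]. Put $\mathbf M=\pi_2^{\mathbb A^1}(\mathrm{Sp})$. The Postnikov tower gives an exact sequence

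$$H^2(Y,\mathbf M)\to K_1\mathrm{Sp}(Y)\to H^1(Y,\mathbf K_2^{MW})\to0 .$$

The kernel of $\mathbf K_2^{MW}\to\mathbf K_2^M$ is $\mathbf I^3$ (see [Car] for $p=2$). It vanishes on $Y$, because symmetric bilinear forms of rank $>4$ are isotropic over fields of transcendence degree $\leq2$ over $k$.

By the Rost–Schmid complex, $H^2(Y,\mathbf M)$ is generated by closed points with coefficients in $\mathbf M_{-2}(k)=\operatorname{Hom}(\mathbf K_2^{MW},\mathbf M)$ [Mor, Theorem 3.37]. It is therefore a sum of images of $H^2(Y,\mathbf K_2^{MW})=\mathrm{CH}^2(Y)$, which is divisible.

Next, $H^1(Y,\mathbf K_2^M)/\ell$ embeds in $H^3(Y,\mathbb Z/\ell(2))$. For $\ell\neq p$, the Merkurjev–Suslin theorem embeds this in $H^3_{\text{ét}}(Y,\mu_\ell^{\otimes2})=0$. For $\ell=p$, it embeds by [GL] in $H^1_{\text{ét}}(Y,\Omega^2_{\log})$. That group is the cokernel of $1-\mathsf C$ on $\Omega^2(Y)$, where $\mathsf C$ is the Cartier operator.

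Choose algebra generators $x_i$ of $k[Y]$ and module generators $\omega_j$ of $\Omega^2(Y)$. Let $F_n$ be the $k$-span of the $x^\alpha\omega_j$ with $|\alpha|\leq n$. Since $\mathsf C(f^p\omega)=f\,\mathsf C(\omega)$, we have $\mathsf C(F_n)\subseteq F_{n/p+c}$ for a constant $c$. So $F_n$ is stable under $\mathsf C$ for large $n$. On a finite-dimensional space over an algebraically closed field, the identity minus a $p^{-1}$-linear map is surjective. Hence the cokernel vanishes. ∎

**Proposition 3.3.** *If $B$ is a finitely generated $\overline{\mathbb F}_p$-algebra of dimension $\leq3$, then $W_E(B)$ is divisible.*

*Proof.* By Lemma 2.4 we may assume $B$ reduced. Its singular locus is then defined by an ideal $I$ with $\dim B/I\leq2$. The ring $B/I$ has stable rank $\leq2$ by [VS, Corollary 17.3].

Since $\dim B\le3$, every class has the form $V(c,a,b)$, and we may arrange that $(c,a,b)\equiv(1,0,0)\bmod I$. By Swan's Bertini theorem [Swa, §1], we can add an element of $(a,b)$ to $c$ so that $c$ is a non-zero-divisor and $B/c$ is smooth. By Lemmas 2.5 and 3.2, the class lies in the image of a divisible group. ∎

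### 3.3. Mixed characteristic

*Proof of Theorem 5.* We first check that Proposition 3.1 applies to each principal localisation $B$ of $C\otimes\mathbb Q$. In the situation of Theorem 1, $\dim B\leq2$, and $K(i)\supseteq\mathbb Q^{\rm ab}$ has cohomological dimension $\leq1$. In that of Theorem 2, $\dim B\leq3$ and $K(i)$ is algebraically closed. In both cases $B\otimes_KK(i)$ and its residue fields have cohomological dimension $\leq3$, by Artin vanishing.

The residue fields of $B$ are not formally real, so they satisfy the same bound by Serre's theorem. In particular $B$ has finite cohomological dimension. The trace from $B\otimes_KK(i)$ is surjective in the top degree, so $\operatorname{cd}B\leq3$. By passing to limits, the conclusion of Proposition 3.1 holds for every localisation of $C\otimes\mathbb Q$.

Let $x\in W_E(C)$ and let $\ell$ be prime. There are an integer $N\geq1$ and $y\in W_E(C_N)$ with $x=\ell y$ over $C_N$. Put $C^\sharp=(1+NC)^{-1}C$.

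The closed points of $\operatorname{Spec}\mathcal O_K$ have algebraically closed residue fields. Indeed, this holds for $K(i)$, and $\overline{\mathbb F}_p$ has no subfield of index 2. By Proposition 3.3 and Lemma 2.4, $x$ is divisible by $\ell$ at every stalk of $C/N$ over the profinite space $\operatorname{Spec}\mathcal O_K/N$. The functor $W_E$ commutes with filtered colimits and finite products, so $x$ is divisible by $\ell$ over $C/N$. By Lemma 2.4 again, $x=\ell z$ over $C^\sharp$ for some $z\in W_E(C^\sharp)$.

Primes not dividing $N$ are invertible in $C^\sharp$, so $C^\sharp_N$ is a localisation of $C\otimes\mathbb Q$. Thus $W_E(C^\sharp_N)$ is torsion free, and $y$ and $z$ agree in it. By Proposition 2.7 they come from some $x'\in W_E(C)$. Moreover $x-\ell x'$ lies in the image of $\pi_1\mathcal W(C_N^\sharp)$, which is divisible. Hence $x$ is divisible by $\ell$. ∎

## 4. Cancellation in corank $\leq1$

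**Theorem 4.1.** *Let $(\mathcal C,\delta)$ be admissible. Suppose that $W_E(C)$ is divisible whenever $C\in\mathcal C$ and $\delta(C)\leq3$. Then over any $A\in\mathcal C$, projective modules of rank $\geq\max(\delta(A)-1,3)$ are cancellative.*

We keep these hypotheses throughout the section. Call a module *transitive* if its automorphism group acts transitively on its unimodular elements. Consider the statement

> $(T_j)$ For every $A\in\mathcal C$, every module $A\oplus P$ of rank $r\geq4$ with $\delta(A)\leq r-j$ is transitive.

Statement $(T_2)$ follows from (D2). Statement $(T_0)$ implies the theorem, by cancelling one free summand at a time. We shall prove that $(T_{j+1})$ implies $(T_j)$ for $j=1$ and $j=0$.

### 4.1. Lifting and transporting automorphisms

We begin with a standard observation. Suppose that $M\otimes_AD_I$ is transitive, and let $u\equiv v\bmod I$ be unimodular elements of $M$. Then

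$$v=gu\quad\text{for some }g\in\operatorname{Aut}(M)\text{ with }g\equiv1\bmod I.\tag{4.1}$$

Indeed, if $(g_1,g_2)$ sends $(u,u)$ to $(v,u)$, take $g=g_1g_2^{-1}$.

**Lemma 4.2.** *Assume $(T_{j+1})$. Let $M$ be projective of rank $r\geq4$ over $A\in\mathcal C$, with $\delta(A)\leq r-j$, and let $I$ be a finitely generated ideal. If the class of $\bar\sigma\in\operatorname{Aut}(M/IM)$ comes from $K_1(A)$, then $\bar\sigma$ lifts to $\operatorname{Aut}(M)$.*

*Proof.* Elementary matrices lift. So for large $k$, the automorphism $\bar\sigma\oplus1$ lifts to some $\tau\in\operatorname{Aut}(M\oplus A^k)$. Let $f$ be the last basis vector, so that $\tau f\equiv f\bmod I$. By $(T_{j+1})$ for $D_I$ and (4.1), there is $g\equiv1\bmod I$ with $gf=\tau f$. Then $g^{-1}\tau$ fixes $f$ and induces a lift on the quotient $M\oplus A^{k-1}$. Repeat until $k=0$. ∎

Next let $M,M'$ be projective over $A\in\mathcal C$, let $s\in A$, and let $\theta:M_s\to M'_s$ be an isomorphism. By (D1), for large $i$ the map $s^iP\to P_s$ is injective for all projective $P$. Fix such an $i$. For large $k$, every $x\in s^kM$ then has a unique image $x'\in s^iM'$ under $\theta$. We call $x'$ the *transport* of $x$. The same applies to linear forms and endomorphisms. Identities between such objects can be checked after inverting $s$, since both sides agree modulo $s^i$.

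**Lemma 4.3.** *In this situation, the following hold for large $k$.*

1. *If $g=1+h$ is an automorphism of $M$ with $h\in s^k\operatorname{End}(M)$, then $1+h'$ is an automorphism of $M'$ with the same class in $K_1(A)$.*
2. *Let $e\in M$ and $e'\in M'$ be unimodular with $\theta e=e'$. Suppose that $M'\otimes D_{(s^i)}$ is transitive for all $i$. Then every unimodular $v\equiv e\bmod s^k$ lies in $\operatorname{Aut}(M)e$.*

*Proof.* For large $a$, there are maps $f:M\to M'$ and $f':M'\to M$ that localise to $s^a\theta$ and $s^a\theta^{-1}$ and satisfy $f'f=s^{2a}$. Write $h=s^{2a}h_0$ with $h_0\in s^i\operatorname{End}(M)$. Then $h'=fh_0f'$. The maps $1+(fh_0)f'$ and $1+f'(fh_0)=g$ are invertible together and have the same class. This proves (1).

For (2), the element $v'=e'+(v-e)'$ is unimodular, because it is so on $\{s\neq0\}$ and on $\{s=0\}$. It is congruent to $e'$ modulo a power of $s$ that grows with $k$. Apply (4.1) to $e'$ and $v'$, and transport the resulting automorphism back to $M$. ∎

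### 4.2. Free modules

**Proposition 4.4.** *Let $j\geq0$ and assume $(T_{j+1})$. If $A\in\mathcal C$, $r\geq4$ and $\delta(A)\leq r-j$, then $A^r$ is transitive.*

*Proof.* Let $v\in\operatorname{Um}_r(A)$. Applying (D2) twice, we may assume that

$$B=A/(v_5,\dots,v_r)\quad\text{and}\quad C=B/v_4$$

satisfy $\delta(B)\leq4-j$ and $\delta(C)\leq3$. Over $B$, put $x=(v_1,v_2,v_3)$ and $c=v_4$. Choose $y\in B^3$ and $c^*\in B$ with $x\cdot y+cc^*=1$.

Let $m$ be divisible by $(r-1)!$ and by the integer $m_0$ of Lemma 2.6. The group $W_E(C)$ is divisible and $V$ is onto. So there is $w\in B^3$, unimodular over $C$, with $V(\bar x)=V(\bar w^{(m)})$. By Lemma 2.3(2),

$$\bar\sigma^T\psi(\bar x,\bar y)\bar\sigma=\psi(\bar w^{(m)},\ast)$$

for some $\bar\sigma\in\mathrm{SL}_4(C)$ with trivial class in $K_1$. By Lemma 4.2, it lifts to $\sigma\in\mathrm{GL}_4(B)$. Rescaling a column by $(\det\sigma)^{-1}\equiv1\bmod c$, we may assume that $\det\sigma=1$.

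Give $B^4\oplus B^4$ the quadratic form $X\cdot Y$. The map $\psi\mapsto\sigma^T\psi\sigma$ is linear and preserves the Pfaffian. It is thus an isometry of the first three hyperbolic planes. Extend it by the identity on the fourth to get $g\in\mathrm O_8(B)$.

Let $\mathrm{EO}_8(B)$ be the group generated by the maps

$$(X,Y)\mapsto(\epsilon X,\epsilon^{-T}Y),\qquad(X,Y)\mapsto(X+\alpha Y,Y),\qquad(X,Y)\mapsto(X,Y+\alpha X),$$

with $\epsilon\in E_4(B)$ and $\alpha$ alternating. We need two properties of it.

* On pairs with $X\cdot Y=1$, it preserves the $E_4(B)$-orbit of $X$. This follows from (U3).
* It is normalised by $g$. Indeed, it is generated by the root subgroups involving the fourth plane. These make up the two groups of Eichler transformations attached to that plane, and $\mathrm O_6(B)$ normalises both.

Put $\xi=((x,c),(y,c^*))$. The first component of $g\xi$ is $(x',c)$, with $x'\equiv w^{(m)}\bmod c$. By (U2),

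$$(x',c)\sim(w^{(m)},c)\sim(w,c^m).$$

So there is $\eta\in\mathrm{EO}_8(B)$ such that $\eta g\xi$ has first component $(w,c^m)$. Since $g^{-1}$ fixes the fourth coordinates, $(g^{-1}\eta g)\xi$ has first component $(u,c^m)$ for some $u\in B^3$. The two properties now give $(x,c)\sim(u,c^m)$ over $B$.

Lifting to $A$, we get $v\sim(u_1,u_2,u_3,v_4^m,v_5,\dots,v_r)$. This row is completable by (U1). ∎

### 4.3. Adding a line bundle

Let $M=A\oplus P$, and let $e^*$ be the first projection. Take $z\in M$ and $z^*\in M^*$ with $z^*(z)=1$. The operator $\Phi(z,z^*)=z\wedge+\iota_{z^*}$ on $\Lambda M$ has square 1 and exchanges the even and odd parts. Define

$$\kappa(z)=\big[\Phi(e,e^*)\Phi(z,z^*)\big|_{\Lambda^{\rm even}M}\big]\in K_1(A).$$

This is a Whitehead torsion of the Koszul complex of $z$, so it does not depend on the contraction $z^*$. It commutes with base change. It is also invariant under elementary transformations of $A\oplus P$, since their generators act on $\Lambda M=\Lambda P\oplus(e\wedge\Lambda P)$ by block unipotent matrices.

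**Lemma 4.5.** *Let $A\in\mathcal C$ and $M=A^{r-1}\oplus L$, where $L$ is a line bundle, $r\geq4$ and $\delta(A)\leq r-1$. Let $z\in M$ be unimodular and let $(r-1)!$ divide $m$. Then $z^{(m)}=\sigma e$ for some $\sigma\in\operatorname{Aut}(M)$ with $[\sigma]\in\mathbb Z\,\kappa(z)$.*

*Proof.* First consider the universal free case $S=\mathbb Z[x,y]/(x\cdot y-1)$, with base point $(e,e^*)$. The scheme $\operatorname{Spec}S$ is an affine space bundle over $\mathbb A^r\smallsetminus\{0\}$. The localisation sequence shows that $\kappa(x)$ generates the kernel of $K_1(S)\to K_1(\mathbb Z)$; see also [Su4, §2].

By (U1), there is $\beta\in\mathrm{SL}_r(S)$ with $\beta e=x^{(m)}$. Multiplying on the right by a constant matrix fixing $e$, we may assume that $\beta=1$ at the base point. Then $[\beta]=b\,\kappa(x)$ for some integer $b$.

Now write $z=(a,p)$. Consider the moves $p\mapsto p+a^mq$ and $a\mapsto a+\phi(p)$. Each changes both $z$ and $z^{(m)}$ by an elementary transformation, so we may use them freely.

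By (D2), the first move achieves $\delta(A/O(p))\leq0$. By (D3), there is then $s$, invertible modulo $O(p)$, with $L_s$ free. For any $k$, the element $p$ is unimodular modulo $s^k$. So the two moves achieve first $a\equiv1$ and then $p\equiv0$ modulo $s^k$. Choose $\phi$ with $\phi(z)=1$ and put $z^*=e^*+(1-a)\phi$. Then $z^*(z)=1$ and $(z,z^*)\equiv(e,e^*)\bmod s^k$.

A trivialisation of $L_s$ gives $\theta:M_s\simeq A_s^r$ respecting $e$ and $e^*$. For large $k$, it transports $(z,z^*)$ to a point $(u,u^*)$ of $\operatorname{Spec}S$, congruent to the base point modulo a high power of $s$. Let $\sigma$ be the transport of $\beta(u,u^*)$ to $M$. Then $\sigma e=z^{(m)}$. Lemma 4.3(1), applied to $\theta$ and to $\Lambda\theta$, gives $[\sigma]=b\,\kappa(u)=b\,\kappa(z)$. ∎

**Proposition 4.6.** *Under the hypotheses of Proposition 4.4, the module $M=A^{r-1}\oplus L$ is transitive for every line bundle $L$.*

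*Proof.* Write $M=A^3\oplus M''$, and let $v=(v',v'')$ be unimodular. By (D2), we may assume that $C=A/O(v'')$ has $\delta(C)\leq3$. By (D3), choose $t$ such that

$$L_t\text{ is free},\qquad\delta(A/t)\leq r-1,\qquad\delta(C/t)\leq2 .$$

By Proposition 4.4 and Lemma 4.3(2), there is $k$ such that all unimodular elements congruent to $e$ modulo $t^k$ lie in the orbit of $e$.

As in the proof of Proposition 4.4, choose a multiple $m$ of $(r-1)!$ and $w\in A^3$, unimodular over $C$, with $V(v')=V(w^{(m)})$ in $W_E(C)$. The element $z=(w,v'')$ is unimodular over $A$. Lemma 2.3(3) gives $v'\sim w^{(m)}$ over $C/t^k$. After an elementary transformation of $M$, we may therefore assume that

$$v\equiv z^{(m)}\bmod t^k.$$

Apply Lemma 4.5 over $A/t^k$. It gives $\bar v=\bar\sigma e$, where $[\bar\sigma]$ is a multiple of $\kappa(\bar z)$. Since $z$ is unimodular over $A$ itself, this class comes from $K_1(A)$. By Lemma 4.2, $\bar\sigma$ lifts to $\sigma\in\operatorname{Aut}(M)$. Then $\sigma^{-1}v\equiv e\bmod t^k$, so $v$ lies in the orbit of $e$. ∎

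### 4.4. The general case

*Proof of Theorem 4.1.* Let $j\geq0$ and assume $(T_{j+1})$. Let $M=A\oplus P$ have rank $r\geq4$, with $\delta(A)\leq r-j$, and let $v=(a,p)$ be unimodular.

By (D2), we may assume that $\delta(A/O(p))\leq1$. By (D2) again, projective modules of rank $\geq2$ over $A/O(p)$ split off a free summand. So $P$ and $A^{r-2}\oplus\det P$ are isomorphic modulo $O(p)$. Lift an isomorphism to a map $A^{r-2}\oplus\det P\to P$, and let $s\in A$ be its determinant. The map is invertible over $A_s$, and $s$ is invertible modulo $O(p)$.

Thus $p$ is unimodular modulo every power $s^k$, and an elementary transformation achieves $v\equiv e\bmod s^k$. Apply Lemma 4.3(2) with $M'=A^{r-1}\oplus\det P$; its hypothesis holds by Proposition 4.6. It shows that $v$ lies in the orbit of $e$. This proves $(T_j)$, and hence the theorem. ∎

*Proofs of Theorems 1, 2 and 6 and of Corollary 3.* Theorem 6 is Theorem 4.1 for the class (a) of Lemma 2.2. Theorems 1 and 2 are Theorem 4.1 for the classes (b) and (c), where the divisibility hypothesis is Theorem 5.

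For Corollary 3(1), apply Theorem 1 to $A\otimes\mathcal O_{\mathbb Q^{\rm ab}}$. For (2), the fibres of a torsion-free $A$ have dimension $\leq d-1$, so Theorem 2 applies to $A\otimes\mathcal O_{\overline{\mathbb Q}}$. In both cases the resulting isomorphism is defined over a finite subextension. ∎

*Remark 4.7.* By Proposition 3.1, the hypothesis of Theorem 6 holds for a noetherian $\mathbb Q$-algebra if its finite algebras of dimension $\leq3$, and their residue fields, have cohomological dimension $\leq3$. This includes the singular real affine algebras without real points considered in [BFL].
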